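\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\bbR{{\mathbb R}}
\newcommand\scri{\mathcal{I}}
\newcommand\calE{\mathcal{E}}
\newcommand\calL{\mathcal{L}}
\newcommand\calP{\mathcal{P}}
\newcommand\D{\nabla}
\newcommand\e{\epsilon}
\newcommand\g{\gamma}
\newcommand\Om{\Omega}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\ric{\operatorname{Ric}}
\newcommand\dv{\operatorname{div}}

\begin{document}
\title[Null lines and rigidity]
{Null lines and the rigidity of Minkowski, de Sitter and anti-de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A null line is an inextendible achronal null geodesic. In Minkowski, de Sitter and anti-de Sitter space all null geodesics are lines, whereas gravitational focusing tends to destroy this property. Several basic results on time delay and positivity of mass \cite{PSW,W,GW} are proved by constructing a null line and then ruling it out by the generic condition. This leaves the problem of identifying the exceptional spacetimes. By Galloway's null splitting theorem \cite{G1}, a null line in a null complete spacetime obeying the null energy condition lies in a totally geodesic null hypersurface. To pass from that one hypersurface to the whole spacetime, field equations have so far been needed. Using Friedrich's conformal equations, Galloway showed that a four dimensional asymptotically simple vacuum spacetime with a null line is Minkowski space \cite{G1} or, if $\Lambda>0$, de Sitter space \cite{G2}. Galloway and Solis \cite{GS}, who expected the vacuum assumption to be inessential, extended the second result, again in dimension four, to matter satisfying the dominant energy condition together with a trace condition, a nondegeneracy condition and a fall-off condition. For $\Lambda<0$ the closest result we know is that of Paternain and Woolgar \cite{PW}, who obtain anti-de Sitter space from the null energy condition, in dimensions three and four, when \emph{every} null geodesic is a line.

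Here we solve the problem for all three signs of $\Lambda$, in every dimension $n\ge4$, and with no matter model. With the asymptotic conditions of Definition~\ref{def:asy}, the result is that \emph{an asymptotically simple spacetime which contains a single null line is isometric to de Sitter, anti-de Sitter or Minkowski space, provided it obeys the null energy condition when $\Lambda\neq0$ and the dominant energy condition when $\Lambda=0$} (Theorems \ref{th:dS}, \ref{th:AdS} and \ref{th:dec}). For $\Lambda\ne0$ this is a comparison theorem in the spirit of Cheng's maximal diameter theorem, with a curvature inequality as its only local hypothesis. For $\Lambda=0$ an example shows that the null, weak and strong energy conditions together do not suffice. If the line has its end points at infinity, the anti-de Sitter theorem holds without asymptotic simplicity, so that black holes and singularities are allowed a priori. Under the dominant energy condition one still obtains constant curvature in this generality for $\Lambda\ge0$.

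It follows that in these settings the generic condition can be dropped from the theorems of Gao and Wald \cite{GW}, the space forms being the only exceptions (Corollaries \ref{cor:dS} and \ref{cor:AdS}). We also determine when the averaged null energy condition for the boundary stress tensor of an asymptotically anti-de Sitter spacetime is saturated, a question left open by Kelly and Wall \cite{KW}. If the null energy condition holds in the interior, saturation along \emph{one} boundary light ray forces the spacetime to be anti-de Sitter space. This supplies the case of equality in the causal approach to positivity of energy \cite{W,PSuW}.

The main idea is to use the totally geodesic hypersurface $N$ as a screen. The event horizon of any other observer cuts $N$ in a full cross section, and all cross sections of $N$ have the area of a horizon in the model space. So equality holds in the area theorem for every observer, and one null line makes all horizons totally geodesic. For $\Lambda<0$ the areas are infinite, and their difference is a boundary flux which vanishes by conservation of energy. For $\Lambda=0$ we use instead a vanishing theorem for conserved tensors with the dominant property.

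Section 2 sets up the comparison of horizons. Sections 3 and 4 treat positive and negative $\Lambda$, and Section 5 the dominant energy condition. Our conventions for null hypersurfaces are those of \cite{G1}; standard facts from causal theory may be found in \cite{HE,ON}.

\section{Light cones with vertex at infinity}

\subsection{Conformal completions}
Throughout, $(M,g)$ is a smooth connected spacetime of dimension $n\ge4$, and $m=n-2$. The null energy condition is $\ric(K,K)\ge0$ for all null $K$. For $K$ null, $R_K$ is the endomorphism $X\mapsto R(X,K)K$ of $K^\perp/K$. For $\kappa=1,0,-1$, let $M_\kappa$ be de Sitter, Minkowski or (simply connected) anti-de Sitter space, of curvature $\kappa$.

\begin{Def}\label{def:asy}
$M$ is \emph{asymptotically de Sitter, flat} or \emph{anti-de Sitter}, according as $\kappa=1,0,-1$, if it is the interior of a spacetime with boundary $(M',g')$, with $g'$ of class $C^3$, and the following hold.
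\begin{enumerate}
\item[(i)] $g'=\Om^2g$, where $\Om\in C^\infty(M')$ is positive on $M$, while on $\scri=\partial M'$ we have $\Om=0$, $d\Om\ne0$ and $g'(d\Om,d\Om)=-\kappa$.
\item[(ii)] $M^\pm=M\cup\scri^\pm$ are globally hyperbolic, i.e., strongly causal with compact causal diamonds. Here, if $\kappa\ge0$, $\scri^+$ and $\scri^-$ are the parts of $\scri$ where $\D'\Om$ is future and past directed. If $\kappa=-1$, then $\scri^\pm=\scri$.
\item[(iii)] If $\kappa=0$, then $g'$ is smooth on $M'$.
\item[(iv)] If $\kappa=-1$, a neighborhood of $\scri$ is identified with a neighborhood of the boundary of $\bbR\times S^{n-1}_+$, the function $\Om$ is the height function of the hemisphere $S^{n-1}_+$, $g'$ is of class $C^{n-1}$, and
\begin{equation}\label{eq:FG}
g'=g'_0+\Om^{n-1}\tau+o(\Om^{n-1}),\qquad g_0'=-dt^2+g_{S^{n-1}},
\end{equation}
where $\tau$ is a smooth symmetric tensor on $\scri=\bbR\times S^m$ which is trace free and divergence free.
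\end{enumerate}
$M$ is \emph{asymptotically simple} if, in addition, every inextendible null geodesic of $M$ has two end points on $\scri$.
\end{Def}

Condition (ii) is a form of cosmic censorship, and permits black holes. Condition (iv) is the usual reflecting boundary condition, $\tau$ being a positive multiple of the boundary stress tensor; see \cite{HIM,KW}. When $\kappa=0$ nothing is assumed at spacelike infinity.

We set $\Lambda=\frac12m(m+1)\kappa$ and $T=G+\Lambda g$, where $G$ is the Einstein tensor. With primes referring to $g'$,
\begin{equation}\label{eq:T}
T=G'+\frac m\Om\big(\D'^2\Om-(\Box'\Om)g'\big)+\frac{m(m+1)}{2\Om^2}\big(g'(d\Om,d\Om)+\kappa\big)g'.
\end{equation}
Thus $\Om T$ extends continuously to $M'$, and smoothly if $g'$ is smooth. In particular, if $M$ has constant curvature, the constant is $\kappa$.

Causal relations involving $\scri^\pm$ are taken in $M^\pm$. They are induced from a spacetime without boundary. For $\kappa\ge0$, attach a collar; a causal curve with both ends in $M^\pm$ cannot enter it. For $\kappa=-1$, take the double of $M'$, whose metric is $C^2$ by \eqref{eq:FG}; curves in the double can be folded back into $M'$. Hence the chronological relation is open, and the ends of a causal curve are timelike related unless the curve is an unbroken null geodesic. Timelike curves can be pushed off $\scri$, so the chronological relation of $M$ is the induced one. By (ii), the sets $J^+(x)$ are closed in $M^-$ and the sets $J^-(x)$ are closed in $M^+$.

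A null $g'$-geodesic tangent to $\scri$ stays in $\scri$. So a null geodesic of $M$ with an end point on $\scri$ arrives transversally. Nearby null geodesics then have nearby end points, and the geodesic is $g$-complete in that direction, since affine parameters $\lambda$ for $g$ and $s$ for $g'$ satisfy $d\lambda=\Om^{-2}ds$. It also follows that an achronal causal curve which meets $M$ can touch $\scri$ only at its ends. In particular, for $q\in\scri^+$, every point of $M\cap\partial I^-(q)$ is joined to $q$ by a null geodesic of $M$.

\subsection{The area of a light cone}
For $q\in\scri^+$, let $\Sigma_q$ be the set of past directed null vectors $v\in T_qM'$ with $d\Om(v)=1$. This is the section of a null cone by a hyperplane whose normal has square $-\kappa$. With the metric induced by $g'_q$, it is therefore the simply connected Riemannian space form of dimension $m$ and curvature $\kappa$. Another choice of $\Om$ gives a canonically isometric manifold. We define $\Sigma_p$ for $p\in\scri^-$ time-dually.

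For $v\in\Sigma_q$ let $\g_v(s)=\exp'_q(sv)$, $s>0$, continued as long as it stays in $M$. Differentiation in $v$ gives linear maps
$$A(v,s):T_v\Sigma_q\to\dot\g_v(s)^\perp/\dot\g_v(s).$$
Give the target the metric induced by the \emph{physical} metric $g$, and set $a=|\det A|$. Since $\Om(\g_v(s))=s+O(s^2)$, we have
\begin{equation}\label{eq:limit}
|A(v,s)X|_g\to|X|\quad\text{and}\quad a(v,s)\to1\qquad\text{as }s\to0.
\end{equation}
The following is the pointwise form of Hawking's area theorem. For cosmological horizons, compare \cite{MKNI}.

\begin{lem}\label{lem:area}
Assume the null energy condition. Suppose $a(v,\cdot)>0$ on $(0,s_0)$, as is the case if $\g_v(s_0)\notin I^-(q)$. Then $a(v,\cdot)$ is nonincreasing and at most $1$ on $(0,s_0]$. If $a(v,s_0)=1$, then $R_{\dot\g_v}=0$ on $(0,s_0]$.
\end{lem}

\begin{proof}
The zeros of $a$ are the points conjugate to $q$, and an achronal segment has none in its interior. Use a $g$-affine parameter $\lambda$, with $\lambda\to-\infty$ as $s\to0$. Then $A'=bA$, where the null Weingarten map $b$ satisfies $b'+b^2+R_K=0$, $K=d\g_v/d\lambda$. So $r=a^{1/m}$ satisfies
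$$r''=-\tfrac1m\big(\ric(K,K)+|b_0|^2\big)r\le0,$$
with $b_0$ the trace free part of $b$. A concave function with a finite limit at $-\infty$ is nonincreasing. If $a(v,s_0)=1$, then $r\equiv1$, so $\operatorname{tr}b=0$ and $b_0=0$, and hence $R_K=0$.
\end{proof}

We use the null splitting theorem in the following form \cite[Theorem 4.1 and Remark 4.2]{G1}.

\begin{thm}[Galloway]\label{th:split}
Let $\eta$ be a null line in a spacetime obeying the null energy condition. If the generators of $\partial I^-(\eta)$ are future complete and those of $\partial I^+(\eta)$ are past complete, then the components of these two sets which contain $\eta$ coincide, and form a smooth closed achronal totally geodesic null hypersurface.
\end{thm}

For the rest of this section, $M$ satisfies Definition \ref{def:asy} and the null energy condition, and $\eta$ is a null line with end points $p\in\scri^-$ and $q\in\scri^+$. The proof of parts (1) and (2) below follows \cite{G1,GS}.

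\begin{prop}\label{prop:N}
The sets $M\cap\partial I^+(p)$ and $M\cap\partial I^-(q)$ are the same smooth totally geodesic null hypersurface $N$, and:
\begin{enumerate}
\item The generators of $N$ are precisely the null geodesics of $M$ issuing from $p$, and also precisely those ending at $q$.
\item $M$ is the disjoint union of $M\cap I^+(p)$, $N$ and $M\cap I^-(q)$.
\item $N\cong\bbR\times\Sigma_p$, and the projection $\pi:N\to\Sigma_p$ along the generators satisfies $|d\pi(X)|=|X|_g$ for all $X\in TN$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $I^+(\eta)=M\cap I^+(p)$. Each point of its boundary in $M$ is reached by a null geodesic from $p$. A generator of the boundary must continue these geodesics without a corner, so it issues from $p$ and is past complete. With the time dual statement, Theorem \ref{th:split} applies. Let $N$ be the hypersurface it provides. Its generators are inextendible in $M$, and all run from $p$ to $q$.

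The set of $v\in\Sigma_p$ with $\g_v\subset N$ is closed, because $N$ is. Assigning to each point of a small cross section of $N$ the tangent at $p$ of the generator through it gives a continuous injection into $\Sigma_p$. By invariance of domain the set is also open, so it is all of $\Sigma_p$. With the time dual, this proves the first assertion and (1).

The sets in (2) are disjoint since $\eta$ is achronal. Their union is closed, by the first assertion. It is open, since points near $N$ lie in $N\cup I^+(N)\cup I^-(N)$. This proves (2).

The generators have no points in $M$ conjugate to $p$, so $(v,s)\mapsto\g_v(s)$ is a diffeomorphism onto $N$. Since $b=0$ on $N$, $A$ is parallel along each generator, and by \eqref{eq:limit} it is an isometry. This proves (3).
\end{proof}

\subsection{Comparison of horizons}
Call $q'\in\scri^+$ \emph{admissible} if $I^+(p)\cap I^-(q')$ meets $M$ and $q\notin J^-(q')$. Fix such a point. No $\g_v$, $v\in\Sigma_{q'}$, is a generator of $N$. If $\g_v$ meets $N$, it therefore does so transversally, and at a single parameter value $s(v)$, after which it lies in $I^-(q)$. On the open set of such $v$ define the $C^1$ map
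$$\Phi(v)=\pi\big(\g_v(s(v))\big)\in\Sigma_p ,$$
and let $J\Phi$ be its absolute Jacobian. Let $H$ be the relatively closed subset where $\g_v(s(v))\notin I^-(q')$. Thus $H$ consists of the rays which are still on the horizon $\partial I^-(q')$ when they reach $N$.

\begin{lem}\label{lem:comp}
We have $\Phi(H)=\Sigma_p$, and $J\Phi\le1$ on $H$. If the nonnegative quantity
$$\Delta(q')=\int_{\Sigma_{q'}}(1-1_H\,J\Phi)$$
vanishes, then for every $v\in\Sigma_{q'}$ and every point $x=\g_v(s)$ of $I^+(p)\cup N$,
\begin{equation}\label{eq:rigid}
x\notin I^-(q')\qquad\text{and}\qquad R_{\dot\g_v(s)}=0 .
\end{equation}
\end{lem}

\begin{proof}
Each generator of $N$ lies in $I^-(q')$ near $p$, and outside the closed set $J^-(q')$ near $q$. So it meets $\partial I^-(q')$, necessarily at a point of some $\g_v$, $v\in H$. Hence $\Phi(H)=\Sigma_p$. Modulo $\dot\g_v$, the differential of $v\mapsto\g_v(s(v))$ is $A(v,s(v))$, and adding a multiple of $\dot\g_v$ to a vector in $\dot\g_v^\perp$ does not change its length. By Proposition \ref{prop:N}(3), $J\Phi(v)=a(v,s(v))$. On $H$ this is at most $1$ by Lemma \ref{lem:area}.

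If $\Delta(q')=0$, the vectors $v\in H$ with $J\Phi(v)=1$ are dense in $\Sigma_{q'}$. For these, $\g_v(s)\in I^+(p)$ implies $s<s(v)$, so \eqref{eq:rigid} follows from the definition of $H$ and Lemma \ref{lem:area}. Both conditions in \eqref{eq:rigid} are closed. They therefore hold for all $v$ when $\g_v(s)\in I^+(p)$, and then also for $s=s(v)$.
\end{proof}

The last step in each of our theorems is the same. The equivalence of null and geodesic completeness used in it is due to Lafuente L\'opez \cite{L}.

\begin{lem}\label{lem:form}
Suppose that at each point of $M\setminus Z$, where $Z$ has empty interior, $R_K=0$ for a nonempty open set of null vectors $K$. Then $M$ has constant curvature $\kappa$. If $M$ is also null complete, it is isometric to $M_\kappa$.
\end{lem}

\begin{proof}
At such a point $R_K=0$ for all null $K$, by analyticity in $K$. So the curvature form vanishes on all degenerate planes, and the sectional curvature at the point is constant \cite[Proposition 8.28]{ON}. Continuity and Schur's lemma give the first claim.

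Let $\phi:\widetilde M\to M_\kappa$ be the developing map of the universal cover. By null completeness, broken null geodesics lift through $\phi$. Given $y\in M_\kappa$, choose a basis of null vectors $e_i$ at $y$. For $\xi\in\bbR^n$, let $c_\xi$ be the broken geodesic which follows in turn the parallel translates of $\xi_1e_1,\dots,\xi_ne_n$. The end point of $c_\xi$ maps a small ball diffeomorphically onto a neighborhood $O$ of $y$. Lifting the $c_\xi$ gives a section of $\phi$ over $O$ through each point of $\phi^{-1}(y)$, and lifting the reversed curves shows that these sections fill $\phi^{-1}(O)$. So $\phi$ is a covering map, and hence an isometry.

The preimage $\widetilde N\subset M_\kappa$ of $N$ is achronal. Each of its components is a closed totally geodesic null hypersurface, and so is the light cone of a point at infinity of $M_\kappa$. Every point off such a cone is timelike related to it. Thus $\widetilde N$ is connected. Since $N\cong\bbR\times\Sigma_p$ is simply connected, the covering $\widetilde M\to M$ has one sheet.
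\end{proof}

\section{The rigidity of de Sitter space}

\begin{thm}\label{th:dS}
Let $M$ be an asymptotically de Sitter, asymptotically simple spacetime obeying the null energy condition. If $M$ contains a null line, then $M$ is isometric to de Sitter space.
\end{thm}

\begin{proof}
We use the notation of Section 2. Let $x\in M\cap I^+(p)$, let $K$ be a future directed null vector at $x$, and let $q'\in\scri^+$ be the end point of the geodesic it generates. By Proposition \ref{prop:N}, $q'\ne q$. As $\scri^+$ is spacelike, $q\notin J^-(q')$. Points of $I^-(x)$ near $x$ lie in $I^+(p)\cap I^-(q')$, so $q'$ is admissible. Now $\Sigma_p$ and $\Sigma_{q'}$ are both unit spheres, and by Lemma \ref{lem:comp} and the area formula,
$$|S^m|=|\Phi(H)|\le\int_HJ\Phi=|S^m|-\Delta(q').$$
Hence $\Delta(q')=0$, and $R_K=0$ by \eqref{eq:rigid}. The time dual argument applies on $M\cap I^-(q)$. Since $M$ is null complete, Lemma \ref{lem:form} finishes the proof.
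\end{proof}

Gao and Wald \cite{GW} obtained the following conclusion from the null generic condition.

\begin{cor}\label{cor:dS}
Let $M$ be asymptotically de Sitter and asymptotically simple, and obey the null energy condition. Unless $M$ is de Sitter space, $J^-(x)$ contains a Cauchy surface for all $x\in M$ in a neighborhood of $\scri^+$.
\end{cor}

\begin{proof}
Let $q\in\scri^+$. By Theorem \ref{th:dS}, each $\g_v$, $v\in\Sigma_q$, contains two timelike related points. This property is open and $\Sigma_q$ is compact, so $S=\partial I^-(x)$ is compact for $x\in M$ near $q$. As $S$ is achronal and edgeless, a generator of $H^+(S)$ through a point $y$ would be past inextendible and imprisoned in the compact set $J^+(S)\cap J^-(y)$. So $H^+(S)$ is empty, and likewise $H^-(S)$. Thus $S\subset J^-(x)$ is a Cauchy surface.
\end{proof}

\section{The rigidity of anti-de Sitter space}

In this section $\kappa=-1$. The \emph{antipode} of $p=(t,X)\in\scri$ is $p^*=(t+\pi,-X)$. For a null geodesic $\g:[-\frac\pi2,\frac\pi2]\to\scri$ from a point to its antipode, with $dt(\dot\g)=1$, put
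$$\calE(\g)=\int_{-\pi/2}^{\pi/2}\tau(\dot\g,\dot\g)\cos^{n-1}\!s\;ds .$$
In a flat conformal chart of $\scri$ in which $\g$ is a complete straight line, this is the usual averaged null energy of the boundary stress tensor.

\begin{thm}\label{th:AdS}
Let $M$ be an asymptotically anti-de Sitter spacetime obeying the null energy condition.
\begin{enumerate}
\item If $M$ contains a null line with both end points on $\scri$, then $M$ is isometric to anti-de Sitter space.
\item $\calE(\g)\ge0$ for all $\g$. If $\calE(\g)=0$ for one $\g$, then $M$ is isometric to anti-de Sitter space.
\end{enumerate}
\end{thm}

\begin{rem}
Asymptotic simplicity is not assumed. The weak inequality in (2) was derived from boundary causality in \cite{KW}, following \cite{W,PSuW}. The conservation of $\tau$ says that no energy enters through $\scri$. Without it one could start from anti-de Sitter space and send in null dust at a late time, as in the Vaidya solutions.
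\end{rem}

\subsection{Causality of the boundary}
The second part of the next lemma is a version of the time delay theorem of \cite{GW}. The null splitting theorem was first applied to spacetimes with $\Lambda<0$ in \cite{GSW}.

\begin{lem}\label{lem:causal}
Let $M$ be as in Theorem \ref{th:AdS}.
\begin{enumerate}
\item If a null line runs from $p\in\scri$ to $q\in\scri$, then $q=p^*$.
\item Points of $\scri$ which are causally (resp., timelike) related in $M'$ are causally (resp., timelike) related in $\scri$.
\end{enumerate}
\end{lem}

\begin{proof}
The metrics $g'$ and $g_0'$ have the same $2$-jet along $\scri$. So along a null geodesic of the double which leaves $p$ at a small angle $\alpha$ to $\scri$, with $\dot t(0)=1$, the signed height is $\alpha\sin s+o(\alpha)$ in $C^1[0,\frac32\pi]$. Its first return to $\scri$ thus tends to $p^*$ as $\alpha\to0$. By Proposition \ref{prop:N} that return is at $q$, which proves (1).

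Suppose $q\in\scri$ is in $J^+(p)$ but not in $J^+(p,\scri)$. The $t$-line through $q$ eventually enters $I^-(p)$ in the past, so we may replace $q$ by the earliest point of this line in $J^+(p)$. Then $q\notin I^+(p)$, and still $q\notin J^+(p,\scri)$. A causal curve from $p$ to $q$ is now achronal and meets $M$, so it is a null line. This contradicts (1). The timelike statement follows, as $I^+(p)\cap\scri$ is an open subset of $J^+(p,\scri)$.
\end{proof}

\subsection{The renormalized area}
Suppose a null line runs from $p_0\in\scri$ to $p_1=p_0^*$. Define $p_j$, $j\in\mathbb Z$, by $p_{j+1}=p_j^*$, and set
$$\calP_j=\scri\cap I^+(p_j)\cap I^-(p_{j+2}),\qquad U_j=M\cap I^+(p_j)\cap I^-(p_{j+2}).$$
By Lemma \ref{lem:causal}, $\calP_j$ is the set of points of $\scri$ not causally related to $p_{j+1}$; it is the boundary of a Poincar\'e patch. In particular, every $q'\in\calP_0$ is admissible.

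\begin{lem}\label{lem:flux}
$\Delta(q')=0$ for all $q'\in\calP_0$.
\end{lem}

\begin{proof}
The closed diamond in $\scri$ between $p_0$ and $q'$ lies in a slightly earlier time translate of $\calP_0$. So there are Poincar\'e coordinates $(t,x,z)$, $x\in\bbR^m$, for the background metric $\Om^{-2}g_0'$, in which $p_0=(-1,0,0)$ and $q'=(1,0,0)$. With $z$ as conformal factor, \eqref{eq:FG} becomes
\begin{equation}\label{eq:poinc}
z^2g=-dt^2+dx^2+dz^2+z^{m+1}\hat\tau+o(z^{m+1}).
\end{equation}
Here $\hat\tau=(z/\Om)^{1-m}\tau$ is trace free and divergence free for $-dt^2+dx^2$, by the conformal covariance of these conditions in dimension $m+1$. Since $z^2g$ is $C^{m+1}$, the first derivatives of the remainder are $o(z^m)$.

Label the rays from $q'$ and from $p_0$ by their initial velocities
$$\big(-1,\sqrt{1-\alpha^2}\,\omega,\alpha\big),\qquad\big(1,\sqrt{1-\beta^2}\,\omega',\beta\big),\qquad\omega,\omega'\in S^{m-1}.$$
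The volume element of $\Sigma_{q'}$ is $\alpha^{-m}(1-\alpha^2)^{(m-2)/2}d\alpha\,d\omega$, and likewise for $\Sigma_{p_0}$. We compute $\Phi$ for small $\alpha$. All estimates are uniform in $\omega$.

Along the ray $(\alpha,\omega)$, for affine parameter $s\in[0,2]$, both $z$ and $\dot z$ are $O(\alpha)$. By \eqref{eq:poinc} the geodesic equations give
$$\ddot t,\ \ddot x=o(\alpha^m),\qquad\ddot z=\tfrac{m+1}2\,\alpha^ms^m\,\hat\tau(\ell,\ell)+o(\alpha^m),$$
where $\ell(s)$ is the velocity of the boundary ray $(0,\omega)$. So $t$ and $x$ differ from their flat values by $o(\alpha^m)$, and when $s=1+o(1)$,
\begin{gather*}
z=\alpha s+\alpha^mF_+(\omega)+o(\alpha^m),\\
F_+(\omega)=\tfrac{m+1}2\int_0^1(1-s)s^m\,\hat\tau(\ell,\ell)\,ds .
\end{gather*}
The same holds for the rays from $p_0$, with the corresponding function $F_-$.

In the double, the boundary ray $(0,\omega)$ from $q'$ crosses the light cone of $p_0$ transversally at $(0,\omega,0)$. Hence for small $\alpha>0$ the ray $(\alpha,\omega)$ meets a ray $(\beta,\omega')$ from $p_0$, at parameter values $s$ and $s'$, where $s,s'\to1$, $\beta\to0$ and $\omega'\to\omega$ as $\alpha\to0$. Equating the values of $z$ gives $\beta/\alpha\to1$. In particular $\beta>0$, so the second ray is a generator of $N$, and $\Phi(\alpha,\omega)=(\beta,\omega')$. Equating the values of $t$ gives $s+s'=2+o(\alpha^m)$, and equating those of $|x|^2+z^2$ gives $s^2=s'^2+o(\alpha^m)$. Thus $s,s'=1+o(\alpha^m)$, and returning to $z$ we find
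\begin{equation}\label{eq:beta}
\beta=\alpha+\alpha^mF(\omega')+o(\alpha^m),\qquad F=F_+-F_- .
\end{equation}

Next, let $r=|x|$ and consider the conformal Killing field
$$\xi=\tfrac12(1-t^2-r^2)\,\partial_t-tr\,\partial_r$$
of the boundary. The current $\hat\tau(\xi,\cdot)$ is conserved. On each of the two cones bounding the diamond $|t|+r\le1$, $\xi$ is $s(1-s)$ times the future directed generator $\partial_t\mp\partial_r$, and the area element of the cross sections is $s^{m-1}d\omega$. The fluxes through the two cones are therefore $\frac2{m+1}\int F_\pm\,d\omega$. They are equal, so
\begin{equation}\label{eq:zero}
\int_{S^{m-1}}F\,d\omega=0 .
\end{equation}
(That the flux of this current measures a renormalized area is familiar from the holographic first law of entanglement \cite{BCHM}.)

Fix $\delta>0$, and let $B_\e=\{\alpha\ge\e\}\subset\Sigma_{q'}$. For small $\e$, \eqref{eq:beta} shows that $\Phi$ maps the complement of $B_\e$ into the complement of
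$$B'_\e=\{\beta\ge\e+\e^m(F(\omega')+\delta)\}\subset\Sigma_{p_0};$$
here we use that $\alpha+\alpha^m(F+\delta)$ is increasing for small $\alpha$, as $m\ge2$. Since $\Phi(H)=\Sigma_{p_0}$, it follows that $B'_\e\subset\Phi(H\cap B_\e)$. Hence
$$\int_{B_\e}(1-1_HJ\Phi)\le|B_\e|-|B'_\e|=\int_{S^{m-1}}(F+\delta)\,d\omega+o(1).$$
Let $\e\to0$ and then $\delta\to0$, and use \eqref{eq:zero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:AdS}(1)]
Write $N_0$ for the hypersurface from $p_0$ to $p_1$. By Lemma \ref{lem:flux}, \eqref{eq:rigid} holds for all $q'\in\calP_0$. Note that $N_0\subset I^-(p_2)$, since a generator of $N_0$ followed by a boundary ray from $p_1$ to $p_2$ has a corner.

\emph{Step 1: the curvature in $U_0$.} Let $x\in U_0\cup N_0$, and let $q'$ be the earliest point in $J^+(x)$ of the $t$-line from $p_0$ to $p_2$. It is neither $p_0$ nor $p_2$, so $q'\in\calP_0$, and a null geodesic of $M$ joins $x$ to $q'$. Thus the open set of null directions at $x$ whose geodesics end in $\calP_0$ is nonempty. By \eqref{eq:rigid}, $R_K=0$ in all these directions.

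\emph{Step 2: a null line from $p_1$ to $p_2$.} Let $\g$ be a past directed null geodesic of $M$ issuing from $p_2$. It starts in $I^+(p_0)$. It contains no point of $I^+(p_0)\cap I^-(p_2)$, for otherwise nearby geodesics from points $q'\in\calP_0$ close to $p_2$ would violate \eqref{eq:rigid}. As $N_0$ lies in the open set $I^-(p_2)$, $\g$ cannot reach $N_0$. So it stays in $I^+(p_0)$, never enters $I^-(p_2)$, and is a null line. Being confined to the compact set $J^+(p_0)\cap J^-(p_2)$, it has a past end point on $\scri$, which is $p_1$ by Lemma \ref{lem:causal}.

By induction in both time directions, we obtain for every $j\in\mathbb Z$ a hypersurface $N_j$ from $p_j$ to $p_{j+1}$ as in Proposition \ref{prop:N}, and Step 1 applies to every $U_j$.

\emph{Step 3: completeness.} Let $y\in N_0$. We claim that every future directed null geodesic from $y$, other than the generator, ends in $\calP_0$. The directions in question form a connected set, and by Step 1 those for which the claim holds form a nonempty open subset. To see that it is closed, let geodesics with end points $q_i\in\calP_0$ converge to a geodesic $\g$ which is not the generator. Then $\g$ lies in the compact set $J^+(y)\cap J^-(p_2)$, so it has an end point $q'\in\scri$, and $q_i\to q'$. There is a corner at $y$, so $q'\in I^+(p_0)$. If $q'\notin\calP_0$, then $q'$ is on the future boundary of $\calP_0$, and so lies on a boundary ray from $p_1$, with $q'\ne p_1$. The corner at $p_1$ then gives $y\in I^-(q')$. Hence $y\in I^-(q_i)$ for large $i$, contrary to \eqref{eq:rigid}. This proves the claim.

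Let $D=\bigcup_j(U_j\cup N_j)$. A future directed null geodesic from a point of $U_j$ either reaches $N_{j+1}$, or stays in $U_j$ and so, by compactness, ends on $\scri$. By the claim, one from a point of $N_j$ stays in $N_j\cup U_j$ and ends on $\scri$. The time dual statements hold as well. So every null geodesic which meets $D$ is complete and contained in $D$. Any two points of $M$ are joined by a broken null geodesic. Hence $D=M$, and $M$ is null complete. Lemma \ref{lem:form} now applies, with $Z=\bigcup N_j$.
\end{proof}

\subsection{A maximum principle at infinity}
Part (2) of Theorem \ref{th:AdS} reduces to part (1) by a Hopf lemma for two null hypersurfaces which touch along $\scri$.

\begin{proof}[Proof of Theorem \ref{th:AdS}(2)]
After a time translation, $\g$ runs from $p=(-\frac\pi2,-e)$ to $q=(\frac\pi2,e)$. Write points of $S^{n-1}_+$ as $X=\sin\rho\,e+\cos\rho\,\omega$, with $\omega$ in the hemisphere $S^m_+$ orthogonal to $e$. Let $\alpha=\alpha(\omega)$ be the height of $\omega$. Then
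$$g_0'=-dt^2+d\rho^2+\cos^2\!\rho\,d\omega^2,\qquad\Om=\alpha\cos\rho .$$
The null $g_0'$-geodesics from $p$ to $q$ are given by $\rho=t$, $\omega=$ const. For $\omega\in\partial S^m_+$, let $\calE(\omega)$ be the value of $\calE$ on the corresponding boundary ray.

The null $g'$-geodesics from $p$ which are close to $\scri$ have no conjugate points for $t\le0$. They cut $\{t=0\}$ in a graph $\rho=f_p(\omega)$ over a collar $\{0\le\alpha\le\alpha_0\}$, with $f_p$ of class $C^2$ up to $\alpha=0$. The past cone of $q$ similarly defines $f_q$. Set $w=f_q-f_p$.

Consider the geodesic $(t,X(t))$ from $p$ with initial direction $\omega$. It stays within $O(\alpha)$ of $\scri$, where the Christoffel symbols of $g'$ and $g_0'$ differ by $O(\alpha^m)$. Its velocity therefore differs from that of the model geodesic by $O(\alpha^m)$, and its position by $O((t+\frac\pi2)\alpha^m)$. So for $t\le0$ the round angle between $\dot X$ and $\partial_\rho$ is $O(\alpha^m)$. Since the curve is null, and $2m>m+1$, \eqref{eq:FG} gives
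$$\dot\rho=|\dot X|\big(1+O(\alpha^{2m})\big)=1-\tfrac12(\alpha\cos t)^{m+1}\tau(\ell,\ell)+o(\alpha^{m+1}),$$
where $\ell$ is the velocity of the boundary ray labeled by the point $\bar\omega\in\partial S^m_+$ nearest to $\omega$. Integrating this, and doing the same from $q$, we obtain $f_p,f_q=O(\alpha^{m+1})$ and
\begin{equation}\label{eq:w}
w=\tfrac12\,\calE(\bar\omega)\,\alpha^{m+1}+o(\alpha^{m+1}).
\end{equation}

We claim that $w\ge0$. If $w<0$ somewhere, replace $q$ by $q_\delta=(\frac\pi2-\delta,e)$ with $\delta>0$ small. The new difference is still negative somewhere, and equals $\delta$ at $\alpha=0$. So it vanishes at some point, and $q_\delta\in J^+(p)$, contrary to Lemma \ref{lem:causal}. Hence $w\ge0$, and $\calE\ge0$.

Now suppose $M$ is not anti-de Sitter space. A zero of $w$ with $\alpha>0$ would give a causal curve from $p$ to $q$ through $M$. As $q\notin I^+(p)$ by Lemma \ref{lem:causal}, this curve would be a null line, which part (1) excludes. So $w>0$ for $\alpha>0$.

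For a graph $\rho=f(\omega)$ in $\{t=0\}$, let $L$ be the future null normal pointing toward increasing $\rho$, with $dt(L)=1$. Its null mean curvatures for $g$ and $g'$ are related by $\theta=\theta'-mL(\Om)/\Om$. Thus, with $\D$ the connection of $S^m$,
$$\theta[f]=-a^{ij}\D_{ij}f+b+\frac m\alpha\,c,\qquad c=-L(\alpha),$$
where $a^{ij},b,c$ are $C^2$ functions of $(\omega,f,\D f)$ up to $\alpha=0$. At $\alpha=0$, the functions $a^{ij}$ and $c$ are those of $g'_0$. There, up to terms quadratic in $(f,\D f)$, $a^{ij}$ is the inverse round metric and $c=\la\D\alpha,\D f\ra$.

By Lemma \ref{lem:area} and its time dual, $\theta[f_p]\le0\le\theta[f_q]$. Subtract these, integrating the linearization of $\theta$ along the segment from $f_p$ to $f_q$. On this segment $f$ and $\D f$ are $O(\alpha)$, so
$$\calL w:=A^{ij}\D_{ij}w-\frac m\alpha\la\D\alpha,\D w\ra+B^i\D_iw+Cw\le0,$$
where $A^{ij}$ differs from the inverse round metric by $O(\alpha)$, and $B^i,C$ are bounded. For $\mu\ge1$ we have $\calL\alpha^\mu=\mu(\mu-m-1)\alpha^{\mu-2}+O(\alpha^{\mu-1})$. After decreasing $\alpha_0$, it follows that
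$$\calL(1+\alpha)<0\quad\text{and}\quad\calL\phi>0,\qquad\text{where }\phi=\alpha^{m+1}+\alpha^{m+3/2}.$$
Choose $\e>0$ with $w\ge\e\phi$ on $\{\alpha=\alpha_0\}$. Then $(w-\e\phi)/(1+\alpha)$ is nonnegative on the boundary of the collar. At a negative interior minimum we would have $\calL(w-\e\phi)>0$, which is false. So $w\ge\e\phi$, and \eqref{eq:w} gives $\calE(\g)\ge2\e>0$.
\end{proof}

Up to a positive normalization, the energy $E$ and momentum $P$ of $M$ are given by
$$E=\int_{\{t=0\}}\tau(\partial_t,\partial_t),\qquad P\cdot e=-\int_{\{t=0\}}\tau(\partial_t,\D X_e),$$
where the integrals are over $S^m$ and $X_e=X\cdot e$.

\begin{cor}\label{cor:AdS}
Let $M$ be asymptotically anti-de Sitter and obey the null energy condition. Unless $M$ is anti-de Sitter space, $E>|P|$, and any two points of $\scri$ joined by a causal curve through $M$ are joined by a timelike curve in $\scri$.
\end{cor}

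\begin{proof}
The second assertion follows from Lemma \ref{lem:causal} and Theorem \ref{th:AdS}(1). For a unit vector $e$, the field $(1-X_e\sin t)\,\partial_t+\cos t\,\D X_e$ is conformal Killing on $\scri$. On the cone $\{\rho=t\}$ it equals $\cos^2\!t\,(\partial_t+\partial_\rho)$. Equating the fluxes of its current through this cone and through $\{t=0\}$ gives $E-P\cdot e=\int_{S^{m-1}}\calE(\omega)\,d\omega$. This is positive by Theorem \ref{th:AdS}(2).
\end{proof}

\section{The rigidity of Minkowski space}

A covariant tensor is called \emph{dominant} if it is nonnegative whenever all its arguments are future causal. The dominant energy condition says that $T$ is dominant.

\begin{thm}\label{th:dec}
Let $M$ be asymptotically flat, or asymptotically de Sitter with $g'$ smooth, and obey the dominant energy condition. If $M$ contains a null line with both end points on $\scri$, then $M$ has constant curvature $\kappa$. If $M$ is also asymptotically simple, it is isometric to $M_\kappa$.
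\end{thm}

Let $N$, $p$, $q$ be as in Proposition \ref{prop:N}. On $N$ we use the $g$-affine null field $K=\Om^2\dot\g_v$, $v\in\Sigma_p$. The theorem will follow from two applications of the next result.

\begin{prop}\label{prop:Q}
Let $Q$ be a smooth, symmetric, dominant, divergence free tensor of rank $r\ge2$ on $M$, such that $\Om Q$ extends smoothly to $M'$. If $Q(K,\dots,K)=0$ on $N$, then $Q=0$ on $M$.
\end{prop}

Energy arguments for dominant tensors go back to Hawking's conservation theorem \cite{HE}; see \cite{BS} for higher rank, and \cite{CCM} for a rigidity theorem on light cones with vertex in spacetime. The difficulty here is that energy might enter $I^+(p)$ from infinity. We exclude this by showing that positivity forces $Q$ to vanish to infinite order on $N$.

\subsection{Vanishing to infinite order}
If $S$ is dominant and all the vectors $Y\pm V_i$ are future causal, then
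\begin{equation}\label{eq:dom}
|S(V_1,\dots,V_r)|\le S(Y,\dots,Y),
\end{equation}
as one sees by writing $V_i$ and $Y$ as the half difference and half sum of $Y\pm V_i$.

At a point of $N$, complete $K$ to a frame $K,e_1,\dots,e_m,L$, with $L$ null, $g(K,L)=-1$, and the $e_A$ orthonormal and orthogonal to $K$ and $L$. Give $K,e_A,L$ the weights $0,1,2$, and give a component of a tensor the sum of the weights of its arguments. For $S$ symmetric of rank $r$, write $S_i=S(K^{r-i},L^i)$, where exponents indicate repeated arguments.

\begin{lem}\label{lem:transport}
Let $S$ be a smooth symmetric dominant tensor near a point of $N$, and let $0\le j<r$. If $S_0=\dots=S_j=0$ on $N$, then all components of $S$ of weight at most $2j+1$ vanish on $N$, and $S_{j+1}$ does not depend on the choice of $L$. If also $(\dv S)(K^{r-1-j},L^j)=0$ on $N$, then $S_{j+1}$ is constant along the generators.
\end{lem}

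\begin{proof}
Apply \eqref{eq:dom} with $Y=K+\e^2L$ and the $V_i$ chosen among $K,\e e_A,\e^2L$. A component of weight $w$, multiplied by $\e^w$, is $O(\e^{2j+2})$. This gives the first claim. The second follows because a change of $L$ adds vectors of lower weight.

Let $Z$ stand for the arguments $(K^{r-1-j},L^j)$. Then
$$(\dv S)(Z)=-(\D_KS)(L,Z)-(\D_LS)(K,Z)+\sum_A(\D_{e_A}S)(e_A,Z).$$
If the frame is parallel translated along a curve tangent to $L$, the function $S(K,Z)$ is nonnegative on both sides of $N$ and zero on $N$. So the second term vanishes. Since $N$ is totally geodesic, the subbundles $\bbR K\subset TN\subset TM|_N$ are parallel along $N$. Hence the components of weight at most $2j+1$ of $\D_{e_A}S$ also vanish, and the sum is zero. Thus $(\D_KS)(L,Z)=0$, and we conclude by taking $L$ parallel along the generator.
\end{proof}

\begin{lem}\label{lem:flat}
A tensor $Q$ as in Proposition \ref{prop:Q} vanishes to infinite order on $N$.
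\end{lem}

\begin{proof}
Suppose the derivatives of $Q$ of order less than $k$ vanish on $N$, where $k\ge0$. We show that those of order $k$ do. Near any point of $N$, the eikonal equation has a solution $u$ with $u=0$ and $\D u=-K$ on $N$. Extend $K$ by $K=-\D u$, extend $L$ as a null field, and write $Q=u^kS$ with $S$ smooth. If $k$ is odd, both $S$ and $-S$ are dominant on $N$, so $S=0$ there. We may thus assume that $k$ is even, so that $S$ is dominant. We first show that
\begin{equation}\label{eq:S}
S_0=\dots=S_{r-1}=0\quad\text{and}\quad(\dv S)(L^{r-1})=0\qquad\text{on }N.
\end{equation}

Let $k=0$, so that $S=Q$, $\dv S=0$ and $S_0=0$. If $S_0=\dots=S_j=0$ and $j+1<r$, then $S_{j+1}$ is constant along each generator $\g_v$, by Lemma \ref{lem:transport}. As $g(K,L)=g'(\dot\g_v,L)$, we can evaluate it using an $L$ which stays bounded in $TM'$ at $p$. There $Q=O(\Om^{-1})$, and at least one argument is $K=O(\Om^2)$. So the constant is zero, and \eqref{eq:S} follows by induction.

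Let $k>0$. Then $\dv Q=0$ reads $k\,S(K,\cdot)=u\,\dv S$, so $S(K,\cdot)=0$ on $N$. The nonnegative function $S(K,L^{r-1})$ vanishes on $N$ and is therefore $O(u^2)$. This gives \eqref{eq:S} again.

By Lemma \ref{lem:transport}, on $N$ we have $S=f\,du^{\otimes r}$, where $f=S_r$ is constant along generators. Equivalently, $\D^kQ=k!\,f\,du^{\otimes(k+r)}$ on $N$, where $du=-g'(\dot\g_v,\cdot)$. This shows that $f$ is independent of the local choices, so $f=f(v)$ is a function on $\Sigma_p$. In a chart at $p$, let $\Psi$ be the array of $k$th partial derivatives of the components of $\Om Q$. It is smooth, and along $\g_v$ it equals $k!\,\Om f(v)\,du^{\otimes(k+r)}$. Differentiating at $s=0$,
\begin{equation}\label{eq:linear}
d\Psi_p(v)=k!\,f(v)\,(-v^\flat)^{\otimes(k+r)},\qquad v^\flat=g'_p(v,\cdot),
\end{equation}
for all $v\in\Sigma_p$. The left side is linear in $v$. Given $v_1\in\Sigma_p$, choose three further elements $v_2,v_3,v_4$ of $\Sigma_p$ in a three dimensional Lorentzian subspace containing $v_1$. Any three of the four are independent, so there is a relation $\sum c_iv_i=0$ with all $c_i\ne0$. On the other hand, the tensors $v_i^{\otimes(k+r)}$ are independent: as $k+r\ge2$, there is a product of $k+r$ linear forms which vanishes at any three of the $v_i$ and not at the fourth. So \eqref{eq:linear} gives $f(v_1)=0$. Thus $S=0$ on $N$.
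\end{proof}

\subsection{The energy argument}

\begin{proof}[Proof of Proposition \ref{prop:Q}]
By Proposition \ref{prop:N}(2) and time duality, it suffices to show that $Q=0$ on $D=I^+(p)\cap I^-(x)$ for each $x\in M$. This open subset of $M$ has compact closure in $M^-$. The closed set $\Gamma=J^+(p)\cap\scri^-$ is $\{p\}$ if $\kappa=1$, and is the future generator of $\scri^-$ from $p$ if $\kappa=0$. By strong causality, $\overline D\cap\scri^-$ lies in a compact embedded arc (or point) $\Gamma_0\subset\Gamma$.

\emph{Step 1: decay.} Since $\Gamma$ has empty interior in $\scri^-$, each point of $\Gamma$ is a limit both of points of $I^+(p)$ and of points of $M\setminus J^+(p)$. So it lies in $\overline N$. By Lemma \ref{lem:flat}, the smooth tensor $\Om Q$ vanishes to infinite order on $\partial I^+(p)=N\cup\Gamma$. From $y\in D$ near $\Gamma_0$, the flow of a fixed past timelike field on $M^-$ reaches $\scri^-$ in time $O(\Om(y))$. As $I^+(p)$ misses $\scri^-$, it has met $\partial I^+(p)$ by then. Taylor's theorem gives
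\begin{equation}\label{eq:decay}
Q=O(\Om^k)\quad\text{on }D,\text{ for every }k.
\end{equation}

\emph{Step 2: a time function.} Put $Y=-\D'\Om$, $\nu=-g'(Y,Y)=Y(\Om)$ and $h=\D'^2\Om$. We claim that $\Om$ can be chosen so that, in $M$ near $\Gamma_0$, $Y$ is future timelike and
\begin{equation}\label{eq:hess}
|h(e_a,e_b)|\le C\nu/\Om
\end{equation}
in a $g'$-orthonormal frame with $e_0=Y/\sqrt\nu$. For $\kappa=1$ this is clear.

For $\kappa=0$, choose $\psi\in C^\infty(M')$ with $Y(\psi)>0$ on $\Gamma_0$, and replace $\Om$ by $e^{c\psi}\Om$, rescaling $g'$ accordingly. This adds $2cY(\psi)$ to the boundary value of the smooth function $\nu/\Om$. For large $c$, $\nu/\Om$ is then positive near $\Gamma_0$. Locally near $\Gamma_0$, choose a smooth null field $V$ on $M^-$ with $g'(Y,V)=-1$, and smooth orthonormal fields $e_2,\dots,e_{n-1}$ orthogonal to $Y$ and $V$. Together with $e_0$ and $e_1=e_0-\sqrt\nu\,V$, they form an orthonormal frame. Now $h(Y,\cdot)=\frac12d\nu$, so $h(Y,Y)$ and $h(Y,e_a)$, $a\ge2$, are $O(\Om)$. It follows that all $h(e_a,e_b)$ are bounded, which is \eqref{eq:hess}.

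\emph{Step 3: $Q=0$ near infinity.} Choose $\e$ so small that Step 2 applies near the closure of $D_0=D\cap\{\Om<\e\}$. Define $W$ by $g(W,\cdot)=-\Om^{-k}Q(\cdot,Y^{r-1})$. It is future causal or zero. We have $\D\Om=-\Om^2Y$, and the Lie derivative of $g$ along $Y$ is $-2\Om^{-2}(h+\nu\Om^{-1}g')$. Since $\dv Q=0$,
$$\Om^k\dv W=-k\Om\,Q(Y^r)+(r-1)\Om^2\big\la Q(\cdot,\cdot,Y^{r-2}),\,h+\nu\Om^{-1}g'\big\ra_{g'} .$$
By \eqref{eq:dom}, $|Q(e_a,e_b,Y^{r-2})|\le Q(Y^r)/\nu$. With \eqref{eq:hess}, we get for large $k$
\begin{equation}\label{eq:div}
\dv W\le-\Om^{1-k}Q(Y^r)\le0 .
\end{equation}
The field $W'=\Om^{-n}W$ has $g'$-divergence $\Om^{-n}\dv W$. It vanishes on $N$, and by \eqref{eq:decay} it decays faster than any power of $\Om$ on $D_0$. So its backward flow from a point of $D_0$ reaches neither $N$ nor $\scri$ in finite time. Being past causal, this flow also preserves $I^-(x)$ and $\{\Om<\e\}$. Hence it maps $D_0$ injectively into itself, and by \eqref{eq:div} its Jacobian for $g'$ is at least $1$. As $D_0$ has finite $g'$-volume, the Jacobian is identically $1$. Thus $Q(Y^r)=0$, and $Q=0$ on $D_0$ by \eqref{eq:dom}.

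\emph{Step 4: $Q=0$ on $D$.} Now $Q|_D$ vanishes outside a compact subset of $M$. As $M$ is globally hyperbolic, it has a smooth function $t$ with $Y=-\D t$ future timelike \cite{BeS}. Define $W$ with this $Y$, and with $e^{-kt}$ in place of $\Om^{-k}$. By compactness and \eqref{eq:dom}, $\dv W\le-e^{-kt}Q(Y^r)$ on $D$ for large $k$. The flow argument of Step 3, applied to $D$, gives $Q=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dec}]
Since $N$ is totally geodesic, the Riccati equation gives $R_K=0$ on $N$. In particular $T(K,K)=0$. By \eqref{eq:T} and the contracted Bianchi identity, Proposition \ref{prop:Q} applies to $T$. So $T=0$, and $M$ is Einstein.

Let $C$ be the Weyl tensor, and consider the Bel--Robinson tensor
\begin{align*}
B_{abcd}={}&C_{aecf}C_b{}^e{}_d{}^f+C_{aedf}C_b{}^e{}_c{}^f-\tfrac12g_{ab}C_{efch}C^{ef}{}_d{}^h\\
&-\tfrac12g_{cd}C_{aefh}C_b{}^{efh}+\tfrac18g_{ab}g_{cd}C_{efhi}C^{efhi}.
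\end{align*}
The following facts hold in every dimension \cite{Se}: $B$ is dominant; $B_{abcd}=B_{bacd}=B_{cdab}$; for timelike $X$, $B(X,X,X,X)=0$ only if $C=0$; and $\D^aB_{abcd}=0$ in an Einstein space. So the symmetrization $Q$ of $B$ is dominant and divergence free. With all indices down, $B$ is conformally invariant, so $Q$ extends smoothly to $M'$. On $N$, $Q(K,K,K,K)=2|R_K|^2=0$, because $M$ is Einstein. By Proposition \ref{prop:Q}, $Q=0$. Thus $C=0$, and $M$ has constant curvature $\kappa$. The last assertion follows from Lemma \ref{lem:form}.
\end{proof}

\subsection{Two examples}
We close by showing that the dominant energy condition is needed in Theorem \ref{th:dec}.

For $\kappa=0$, let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. On $\bbR^2\times\bbR^m$ consider
$$g=-e^{-2\chi(u)\chi(v)}du\,dv+dx^2 .$$
The first factor has Gauss curvature $-\mu$, where $\mu=4e^{2\chi(u)\chi(v)}\chi'(u)\chi'(v)\ge0$. Hence $G=\mu\,dx^2$, and the null, weak and strong energy conditions hold. The level sets of $u+v$ are Cauchy surfaces, and the region $u+v<0$ is a half space in Minkowski space. Where $u+v>2$ we have $\chi(u)\chi(v)=\chi(u)+\chi(v)-1$, so that $g=-dU\,dV+dx^2$ with $dU=e^{1-2\chi(u)}du$ and $dV=e^{1-2\chi(v)}dv$. This region is the future, in Minkowski space, of a spacelike graph whose slope is bounded away from $1$. Attaching the standard $\scri^-$ and $\scri^+$ to the two regions makes the spacetime asymptotically flat and asymptotically simple. It is not flat, and yet the curves on which $u$ and $x$ are constant are null lines.

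For $\kappa=1$, write the expanding flat patch of de Sitter space as $\phi^{-2}(-dt^2+dx^2)$, with $\phi=-t>0$. In the future of the point $(-1,0)$, add to $\phi$ the term $F\big((t+1)^2-|x|^2\big)$, where $F$ is smooth, convex, zero on $(-\infty,0]$ and positive on $(0,\infty)$. The new $\phi$ is convex along null straight lines, which by \eqref{eq:T} is the null energy condition. Omit the closed unit ball from $\scri^+$. The result is asymptotically de Sitter and does not have constant curvature, while the boundary of the patch is still ruled by null lines from $\scri^-$ to $\scri^+$. This also shows that asymptotic simplicity cannot be dropped from Theorem \ref{th:dS}.

\end{document}
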